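# Large gap asymptotics for all β: the Dyson–Widom constants in the bulk and at the soft and hard edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ and every fixed $k\ge0$, we prove the complete asymptotic expansion, including the constant term, of the probability that a long interval contains exactly $k$ points of the $\mathrm{Sine}_\beta$, $\mathrm{Airy}_\beta$ or hard-edge process. This determines Dyson's constant for all $\beta$. It also proves the formula of Borot, Eynard, Majumdar and Nadal for the left tail of the Tracy–Widom $\beta$ law. The proof uses integration by parts, a stability estimate based on monotonicity, and Selberg's integral.

## 1. Introduction

Chen and Zhang [CZ] studied the probability that the Jacobi unitary ensemble has no eigenvalue in $(0,t)$. They showed that its logarithmic derivative solves a Painlevé VI equation, and they computed the "Dyson–Widom constant" in its behaviour as $t\to1$. Behind this lies a problem that goes back to Dyson [D1]: find the large gap asymptotics of the universal limit processes of random matrix theory, constants included, at every inverse temperature $\beta$. We solve this problem.

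Consider three probabilities.

* $E^{\rm b}(k;s)$: the $\mathrm{Sine}_\beta$ process of density one has exactly $k$ points in $(-s/2,s/2)$.
* $E^{\rm s}(k;s)$: the $\mathrm{Airy}_\beta$ process of [RRV] has exactly $k$ points in $(-s,\infty)$. For $k=0$ this is $\mathbb P(\mathrm{TW}_\beta\le -s)$.
* $E^{\rm h}(k;s)$: the hard-edge process of [RR] has exactly $k$ points in $(0,s)$. This process is the limit of the points $4n\lambda_i$ for the Laguerre weight $\lambda^{\beta a/2}e^{-\beta\lambda/2}$, where $a>-2/\beta$.

### Previous results

For $\beta=2$ and $k=0$, the constants were established in [K, E1, DIKZ] in the bulk, in [DIK, BBD] at the soft edge, and in [E3, DKV] at the hard edge. For $\beta=1,4$ see [E2, BBD]. For $k\ge1$ at classical $\beta$ see [BTW, TW]. These works rely on determinantal or Pfaffian structure.

For general $\beta$, the best results I know of are the following.

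* **Bulk.** Valkó and Virág [VV] found the asymptotics of $E^{\rm b}(0;s)$ up to an undetermined constant factor.
* **Hard edge.** Ramírez, Rider and Zeitouni [RRZ] did the same for $E^{\rm h}(0;s)$. Forrester obtained constants under integrality conditions on the parameters; see [F1].
* **Soft edge.** Ramírez, Rider and Virág [RRV] proved the leading term, $\log E^{\rm s}(0;s)\sim-\beta s^3/24$.

Borot and Guionnet [BG] proved complete expansions for macroscopic gaps at an edge, but without the uniformity needed to reach the limit processes. Finer predictions are due to Dyson [D2], Fogler and Shklovskii [FS], Chen and Manning [CM], Forrester and Witte [FW], Borot, Eynard, Majumdar and Nadal [BEMN], and Forrester [F1, F2]. They are collected in [F2].

### The result

Put
$$\kappa=\frac\beta2,\qquad q=1-\frac1\kappa,\qquad \gamma=\frac{\kappa+\kappa^{-1}-3}{4},$$
$$K=k(k+q),\qquad B=k(k+a)+\frac{a(a-q)}2 .$$
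Let $D(x)=\partial_t|_{t=0}\sum_{i,j\ge0}(x+i+j\kappa)^{-t}$, defined by analytic continuation. This is the logarithm of Barnes' double gamma function. Set
$$\Omega=\kappa^{\gamma/3}e^{D(1)},\qquad \Pi_k=\prod_{j=1}^k\frac{\Gamma(j\kappa)}{\sqrt{2\pi}} .$$
The symbol $\simeq$ denotes an asymptotic expansion: truncation at any order leaves an error bounded by a constant times the first omitted power.

**Theorem 1.** *Fix $\beta>0$, an integer $k\ge0$, and $a>-2/\beta$. As $s\to\infty$,*
$$\log E^{\rm b}(k;s)\simeq-\frac{\kappa\pi^2s^2}{8}+\kappa(2k+q)\frac{\pi s}2+\Big(\gamma-\frac{\kappa K}2\Big)\log\frac{\pi s}2+\log C^{\rm b}+\sum_{i\ge1}c^{\rm b}_is^{-i},$$
$$\log E^{\rm s}(k;s)\simeq-\frac{\kappa s^3}{12}+\frac{\sqrt2}3\kappa(2k+q)s^{3/2}+\Big(\frac\gamma2-\frac{3\kappa K}4\Big)\log s+\log C^{\rm s}+\sum_{i\ge1}c^{\rm s}_is^{-3i/2},$$
$$\log E^{\rm h}(k;s)\simeq-\frac{\kappa s}4+\kappa(2k+a)\sqrt s-\frac{\kappa B}2\log s+\log C^{\rm h}+\sum_{i\ge1}c^{\rm h}_is^{-i/2},$$
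*where*
$$C^{\rm b}=\Omega^3\,\Pi_k\,\kappa^{-\kappa K/2}\,2^{-1-13\gamma/3-3\kappa K/2},$$
$$C^{\rm s}=\Omega\,\Pi_k\,\kappa^{-\kappa K/2}\,2^{-1-25\gamma/6-7\kappa K/4},$$
$$C^{\rm h}=e^{D(1)-D(1+\kappa(a+k))}\,\Pi_k\,\kappa^{-\kappa B}\,2^{-2\kappa k(k+a)-\kappa qa}.$$
*Each coefficient $c_i$ is given by finitely many steps of the recursion (5.2), through (5.4) and (7.2).*

For $\beta=2$ and $k=0$ the constants reduce to the known values $2^{1/12}e^{3\zeta'(-1)}$, $2^{1/24}e^{\zeta'(-1)}$ and $G(1+a)(2\pi)^{-a/2}$, where $G$ is Barnes' function. In the notation of [F2], $\Omega=\sqrt{2\pi}/\rho_2(1,2/\beta)$.

Theorem 1 proves the conjecture of [BEMN] and Forrester's conjecture for the bulk constant. These are Conjectures 3 and 7 in the arXiv version of [F2]. It also proves Conjectures 4 and 5 there for fixed $k$, with explicit constants. (The factor $2\sqrt2/3$ printed in Conjecture 5 should read $\sqrt2/3$, as in Conjecture 3.)

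Theorem 2 in Section 7 is a finite-$n$ version, uniform from microscopic to macroscopic gaps. It covers the gap probability of [CZ] for all $\beta$.

### Method

As in [DIK, DIKZ], we integrate a logarithmic derivative, starting where the gap fills almost all of the space. The expansion of that derivative comes from loop equations, as in [BEMN, BG]. Testing a loop equation against powers of its own main term is an idea of Bourgade, Mody and Pain [BMP].

The main new ingredient is Proposition 3. In our three ensembles the loop equation has a single unknown parameter, and monotonicity of the Stieltjes transform inside the gap controls it. This gives an estimate for the *conditioned* ensemble that holds down to the microscopic scale. It takes the place of Riemann–Hilbert analysis.

## 2. Three ensembles and their loop equations

Let $\tau\in(0,1)$. We use three $n$-point $\beta$-ensembles. Each has a distinguished interval, called the gap, and a local coordinate $x$.

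* **Bulk.** The circular ensemble with angles $\phi_i$. The gap is $|\phi|<\alpha$, where $\tau=\sin(\alpha/2)$. Put $x=\tau^{-1}\tan(\phi/2)$.
* **Soft.** The Laguerre ensemble with weight $e^{-\kappa\lambda}$. The gap is $\lambda>4n\eta$, where $\eta=\frac{1-\tau}{1+\tau}$. Put $v=\frac{2n\tau}{1+\tau}$ and $\lambda=2v(\tau^{-1}-x)$.
* **Hard.** The Jacobi ensemble with weight $\lambda^{\kappa a}(1-\lambda)^{\kappa b}$ on $(0,1)$, where $a,b>-1/\kappa$. The gap is $\lambda<\tau^2$. Put $\lambda=\tau^2x$.

In each case the $x_i$ have density proportional to $\prod_{i<j}|x_i-x_j|^{2\kappa}\prod_i w(x_i)$. Let $G(z)=\sum_i(z-x_i)^{-1}$. In the following table, $R=\sqrt\sigma$ with $R(0)=1$.

| | bulk | soft | hard |
|---|---|---|---|
| $w(x)$ | $(1+\tau^2x^2)^{-\kappa(n-q)}$ | $e^{2\kappa vx}$ | $x^{\kappa a}(1-\tau^2x)^{\kappa b}$ |
| state space | $\mathbb R\cup\{\infty\}$ | $(-\infty,\tau^{-1}]$ | $[0,\tau^{-2}]$ |
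| gap | $(1-\tau^2)x^2<1$ | $x<1$ | $x<1$ |
| $\sigma(z)$ | $1-(1-\tau^2)z^2$ | $(1-z)(1-\tau z)$ | $(1-z)(1-\tau^2z)$ |
| $u(z)$ | $1+\tau^2z^2$ | $1$ | $1$ |
| $p(z)$ | $\sigma u$ | $\sigma$ | $z\sigma$ |
| $H(z)$ | $uG-n\tau^2z$ | $G+v$ | $G$ |
| $g(z)$ | $-z/R$ | $-z/R$ | $-1/R$ |
| $\ell(z)$ | $0$ | $0$ | $a\sigma-b\tau^2z(1-z)$ |
| $N$ | $n\tau$ | $v\sqrt\tau$ | $\tau\sqrt{n(n+a+b-q)}$ |
| $\nu$ | $1$ | $2$ | $2$ |
| $J$ | $2k+q$ | $2k+q$ | $2k+a$ |

Let $P_n(\tau)$ be the probability that exactly $k$ particles lie in the gap. From now on $\mathbb P$, $\mathbb E$ and the $L^j$ norms $\|\cdot\|_j$ refer to the law **conditioned on this event**. The other $n-k$ particles are called *outer*. They satisfy $|x|\ge1$.

The large parameter is $N$. Each estimate in Sections 3–5 holds when $N$ exceeds a threshold. Thresholds and constants may depend on $\beta,k,a,b$ and on the order of the estimate, but never on $n$ or $\tau$. We write $O(N^{-\infty})$ for a quantity that is $O(N^{-j})$ for every $j$.

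For a vector field $h$, put $\partial_h=\sum_ih(x_i)\partial_{x_i}$ and
$$\operatorname{div}h=\sum_i\Big(h'+h\frac{w'}w\Big)(x_i)+\kappa\sum_{i\ne j}\frac{h(x_i)-h(x_j)}{x_i-x_j}.$$
Call $h$ *admissible* if it is smooth on the state space (a circle in the bulk case), vanishes at the finite endpoints of the gap and of the state space, and grows at most linearly in the soft case. The flow of a real admissible field preserves the conditioning event. Changing variables along it gives
$$\mathbb E[F\operatorname{div}h+\partial_hF]=0\tag{2.1}$$
for smooth $F$ with $F$ and $\partial_hF$ bounded. By linearity, (2.1) also holds for complex $h$.

Define
$$h_z(x)=\frac{p(x)}{z-x},\qquad U=\frac p{u^2}\big(H^2-N^2g^2+quH'\big)+\ell H,$$
$$\mathsf S[f](z,\zeta)=u(\zeta)\,\partial_\zeta\frac{(pf/u)(z)-(pf/u)(\zeta)}{z-\zeta}.$$
Write $\equiv$ for equality up to a term independent of $z$.

**Lemma 1.** *We have $\operatorname{div}h_z\equiv\kappa U(z)$ and $\partial_{h_z}H(\zeta)\equiv\mathsf S[H](z,\zeta)$.*

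*Proof.* Let $T=G^2+qG'+\frac{w'}{\kappa w}G$. Since $pw'/w$ is a polynomial, the rational functions $\kappa pT(z)$ and $\operatorname{div}h_z$ have finite poles only at the $x_i$. Their principal parts there agree, and $\operatorname{div}h_z$ vanishes at $z=\infty$. So $\kappa^{-1}\operatorname{div}h_z$ is $pT$ minus its polynomial part.

Expand $G=n/z+(\sum x_i)/z^2+\cdots$. Up to a constant, the polynomial part of $pT$ in the three cases is
$$\tau^2(1-\tau^2)n(n-q)z^2,\qquad 2vn\tau z,\qquad \tau^2n(n+a+b-q)z .$$
In terms of $H$, this gives
$$\kappa^{-1}\operatorname{div}h_z\equiv\begin{cases}\sigma\big((H^2+n^2\tau^2)/u+qH'\big)&\text{bulk},\\ \sigma(H^2+qH'-v^2)-2vn\tau z&\text{soft},\\ p(H^2+qH')+\ell H-\tau^2n(n+a+b-q)z&\text{hard}.\end{cases}\tag{2.2}$$
The soft identity holds for any constant $v$. With our choice of $v$, the three right sides equal $U+N^2$, $U-v^2$ and $U$.

For the second claim, use square brackets for divided differences. Partial fractions give
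$$\partial_{h_z}G(\zeta)=\partial_\zeta(pG)[z,\zeta]-\sum_i\partial_\zeta p[x_i,z,\zeta]\equiv\partial_\zeta(pG)[z,\zeta]-np_4z,$$
where $p_4$ is the coefficient of $z^4$ in $p$. Now $pG-pH/u$ is a polynomial of degree at most three, with cubic coefficient $np_4$. Its contribution cancels $np_4z$. Multiply by $u(\zeta)$. ∎

**Lemma 2.** *The number $A=\mathbb EU(z)$ does not depend on $z\in\mathbb C\setminus\mathbb R$, and*
$$\frac{d}{d\tau}\log P_n=-\nu\kappa\,\frac{N^2+A}{\tau(1-\tau^2)}.\tag{2.3}$$

*Proof.* For nonreal $z,z_0$ the field $h_z-h_{z_0}$ is admissible. So (2.1) with $F=1$ gives the first claim. In the soft and hard cases $h_z$ itself is admissible, and hence $A=\mathbb EU(\infty)$.

In the three cases take $h=\sin\phi\,\partial_\phi$, $\lambda\partial_\lambda$ and $\lambda(1-\lambda)\partial_\lambda$. These flows preserve the state space and move the gap, with $\dot\tau$ equal to $\tau(1-\tau^2)$, $-(1-\tau^2)/2$ and $\tau(1-\tau^2)/2$. A change of variables gives $\dot\tau\,\partial_\tau\log P_n=\mathbb E\operatorname{div}h$. The respective values of $\kappa^{-1}\operatorname{div}h$ are
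$$(n-q)\sum\cos\phi_i=-N^2-\tfrac12\big(U(\mathrm i/\tau)+U(-\mathrm i/\tau)\big),$$
$$n(n-q)-\sum\lambda_i=\tau^{-1}\big(N^2+U(\infty)\big),$$
$$n(n+a-q)-(2n+a+b-2q)\sum\lambda_i=-N^2-U(\infty).$$
The last two equalities come from expanding $U$ at infinity. For the first, use $U+N^2=pT+\tau^2n(n-q)\sigma$. At $z=\pm\mathrm i/\tau$ this equals $(n-q)(n-2zG(z))$. Taking expectations proves (2.3). ∎

## 3. The a priori estimate

Let $H_{\rm out}$ be $H$ with the gap particles omitted. In the three cases it is
$$\sum_{x\text{ outer}}\frac{1+\tau^2zx}{z-x},\qquad v+\sum_{x\text{ outer}}\frac1{z-x},\qquad\sum_{x\text{ outer}}\frac1{z-x}.$$
It is holomorphic in the unit disc, and in all cases
$$H_{\rm out}'(z)=-\sum_{x\text{ outer}}\frac{u(x)}{(z-x)^2}.\tag{3.1}$$
So it decreases on every real interval free of outer particles.

**Proposition 3.** *There is $\delta\in(0,1/2)$ such that, for every $j$,*
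$$\Big\|\sup_{|z|\le1/2}|H_{\rm out}(z)-Ng(z)|\Big\|_j=O(N^{1-\delta}).$$

*Proof.* In this proof $H$ means $H_{\rm out}$. Let $I=[-\frac12,\frac12]$ in the bulk and hard cases, and $I=[-\tau^{-1},\frac12]$ in the soft case. Put $\langle z\rangle=1+|z|$ and $\tilde p=p/u^2$. On $I$ we have $|\tilde p|\le C\langle z\rangle$ and $|\tilde p'|\le C$. Define
$$V=\tilde p\,(H^2-N^2g^2),\qquad W=\int_I\frac{|V'(z)|}{\langle z\rangle}\,dz,$$
$$M=N+\sup_{z\in I}\big(\langle z\rangle^{-3/4}|H(z)|+\langle z\rangle^{1/4}|H'(z)|\big).$$
For fixed $n$ and $\tau$, the random variables $M$ and $W$ are bounded.

**Step 1: $\|W\|_{2j}\le C_j\|M\|_{2j}$.**

Fix $z\in I$ and put $M_z=M\langle z\rangle^{-1/4}$. Let
$$h(x)=\frac{p(x)}{(z-x)^2}=-\partial_zh_z(x)$$
act on the outer particles only. This field is smooth on the outer region and vanishes at its endpoints, so (2.1) applies. On that region $|h(x)|\le Cu(x)/\langle z\rangle$ and $|x-z|\ge\langle z\rangle/3$. By (3.1), at the point $z$,
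$$|H''|+|\partial_hH|\le C|H'|/\langle z\rangle,\qquad|\partial_hH'|\le C|H'|/\langle z\rangle^2 .\tag{3.2}$$
The random part of $V'$ is $\tilde p'H^2+2\tilde pHH'$. Hence
$$|\partial_hV'(z)|\le CM_z^2.\tag{3.3}$$

We claim that
$$\operatorname{div}h=-\kappa V'(z)+O(M_z).\tag{3.4}$$
The divergence is that of an $(n-k)$-particle system, plus the interaction with the gap particles.

For the first part, apply $-\kappa\partial_z$ to (2.2), with $n$ replaced by $n-k$ and $v$ unchanged. Besides $-\kappa V'$, this produces $-\kappa(qpH'/u+\ell H)'$, which is $O(M_z)$ by (3.2). It also produces a deterministic term of size $O(n\tau^2)$. This term is $O(N)$ in the bulk and hard cases, and $O(N\sqrt\tau)=O(N\langle z\rangle^{-1/2})$ in the soft case.

For the second part, let $y$ be a gap particle. In the soft and hard cases it contributes $2\kappa\sum_xh(x)/(x-y)$. Since $x-y\ge x-1$, each summand is bounded by $(x-z)^{-2}$ in the soft case and by $4/x$ in the hard case. The sums are therefore $O(|H'(z)|)$ and $O(|H(0)|)$.

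In the bulk, each $y$ also accounts for a factor $u(x)^{-\kappa}$ of the weight. The summand becomes
$$\frac{\sigma(x)(1+\tau^2xy)}{(z-x)^2(x-y)}=\frac{\sigma(x)}{x(z-x)^2}+\frac{y\sigma(x)}{x(x-y)}\,\frac{u(x)}{(z-x)^2}=-\frac{1-\tau^2}x+O\Big(\frac{u(x)}{x^2}\Big).$$
Here $|y\sigma(x)/(x(x-y))|\le2$, because $|y|\le(1-\tau^2)^{-1/2}\le|x|$. The sum is $O(|H(0)|+|H'(0)|)$. This proves (3.4).

Take $F=V'(z)^{2j-1}$ in (2.1). By (3.3) and (3.4),
$$\mathbb E|V'|^{2j}\le C_j\,\mathbb E\big[M_z|V'|^{2j-1}+M_z^2|V'|^{2j-2}\big].$$
Hölder's inequality gives $\|V'(z)\|_{2j}\le C_j\|M\|_{2j}\langle z\rangle^{-1/4}$. Since $\langle z\rangle^{-5/4}$ is integrable, Step 1 follows.

**Step 2: deterministic stability.**

Put $Y=W+W^2/N^2$. We show that every configuration satisfies
$$M\le C(N+\sqrt Y),\qquad \sup_{[1/4,1/2]}|H-Ng|\le C\sqrt Y.\tag{3.5}$$
By the definition of $W$,
$$|V(z)-V(0)|\le\langle z\rangle W\qquad(z\in I).\tag{3.6}$$

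*Bulk and soft cases.* Here $V=\tilde pH^2-N^2z^2/u$ and $V(0)=H(0)^2\ge0$. Also $\tilde p(\frac12)\le\frac45$, and on $I$ we have $u\le\frac54$ and $\tilde p\ge c\langle z\rangle$. There are three possibilities.

* $H(z_0)=0$ for some $z_0\in I$. Then (3.6) gives $V(0)\le\langle z_0\rangle W-\frac45N^2z_0^2\le Y$.
* $H>0$ on $I$. Since $H$ decreases, $V(\frac12)\le\frac45V(0)$. Then (3.6) gives $V(0)\le\frac{15}2W$.
* $H<0$ on $I$. In the bulk, the previous argument applies at $-\frac12$. In the soft case this cannot happen, because $H(-\tau^{-1})\ge v-\frac{n\tau}{1+\tau}>0$.

Thus $H(0)^2\le CY$. By (3.6), $|H^2-N^2g^2|\le CY$ on $I$. Since $g^2\le C\langle z\rangle$,
$$|H(z)|\le C(N+\sqrt Y)\langle z\rangle^{1/2}\qquad(z\in I).\tag{3.7}$$

*Hard case.* Here $V(0)=0$, so $|H^2-N^2g^2|\le CY$ on $[\frac14,\frac12]$. Since $H$ is negative and decreasing, $|H|\le|H(\frac12)|$ on $I$. So (3.7) holds again.

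*All cases.* By (3.1), the values of $|H'|$ on $[-\frac12,\frac12]$ are comparable to each other. Hence they are at most $C(H(-\frac12)-H(\frac12))$. For $z<-\frac12$ in the soft case, monotonicity of $|H'|$ gives $|zH'(z)|\le H(z)-H(0)$. Together with (3.7), this proves the first bound in (3.5).

On $[\frac14,\frac12]$ we have $g<0$, $\big||H|-N|g|\big|\le C\sqrt Y$, and $H\le H(0)\le C\sqrt Y$. These facts give the second bound.

**Step 3: conclusion.**

By (3.5), $M\le C(N+W/N)$. Step 1 then gives
$$\|M\|_{2j}\le CN+C_j\|M\|_{2j}/N .$$
So $\|M\|_{2j}=O(N)$ for large $N$. It follows that $\|W\|_{2j}$ and $\|Y\|_j$ are $O(N)$.

On $|z|\le\frac34$, (3.1) gives $|H'(z)|\le16|H'(0)|$, so $|H-Ng|\le CM$ there. Apply the two-constants theorem in this disc slit along $[\frac14,\frac12]$. With (3.5), it gives an absolute constant $\delta\in(0,\frac12)$ such that
$$\sup_{|z|\le1/2}|H-Ng|\le CY^{\delta}M^{1-2\delta}.$$
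Hölder's inequality completes the proof. ∎

## 4. The particles in the gap

**Lemma 4.** *With probability $1-O(N^{-\infty})$, all gap particles lie in $[-\frac1{16},\frac1{16}]$.*

*Proof.* Let $k\ge1$. Given the outer particles, the gap particles have law proportional to
$$\exp\Big(2\kappa\sum_j\Psi(y_j)\Big)d\varpi(y),\qquad\Psi(y)=\int_0^y\frac{H_{\rm out}}u .$$
Here $d\varpi=\prod_{i<j}|y_i-y_j|^{2\kappa}\prod_jw_0(y_j)\,dy_j$, where $w_0$ is $u^{-\kappa(k-q)}$, $1$ and $w$ in the three cases.

By Proposition 3 and Markov's inequality, we may assume that $|H_{\rm out}-Ng|\le N^{1-\delta/2}$ on $|z|\le\frac12$. For $y$ in the gap we then have the following bounds.

* If $|y|\le1/N$, then $\Psi(y)\ge-C$.
* If $|y|\le\frac1{16}$, then $\Psi(y)\le N^{1-\delta/2}$.
* If $|y|\ge\frac1{16}$, then $\Psi(y)\le-cN$, and in the soft case $\Psi(y)\le-cN|y|$. This uses that $H_{\rm out}$ decreases on the whole gap.

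The first bound shows that the normalizing integral is at least $N^{-C}$.

In the hard case, the mass of $\varpi$ is bounded uniformly in $\tau$, since $\kappa a,\kappa b>-1$. The same holds in the bulk. Indeed, on the gap both $|y-y'|/\sqrt{u(y)u(y')}$ and $\int dy/u$ are at most $\alpha/\tau\le\pi$. In the soft case we use the exponential decay in $|y|$ instead.

In each case, the region where some $|y_j|\ge\frac1{16}$ contributes $O(e^{-c'N})$ to the integral. ∎

## 5. Expansion of the logarithmic derivative

**Proposition 5.** *There are continuous functions $A_0,A_1,\dots$ on $[0,1]$ such that, uniformly in $n$ and $\tau$,*
$$A\simeq-JN+\sum_{i\ge0}A_i(\tau)N^{-i}\qquad(N\to\infty).$$
*Moreover,*
$$A_0=\begin{cases}\frac K2(1+\tau^2)-\frac\gamma\kappa(1-\tau^2)&\text{bulk},\\[2pt] \frac K4(1+\tau)^2+\big(\frac K8-\frac{\gamma}{4\kappa}\big)(1-\tau)^2&\text{soft},\\[2pt] \frac B2(1+\tau^2)+\frac{ab}2\tau^2&\text{hard}.\end{cases}\tag{5.1}$$

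*Proof.* Put $X=H-Ng$. In all cases $pg/u=-zR$. Therefore
$$U=N(LX+r)+Q[X],$$
where
$$L=-\frac{2zR}u,\qquad r=\frac{qpg'}u+\ell g,\qquad Q[X]=\frac p{u^2}(X^2+quX')+\ell X .$$

Choose a smooth $\chi_0$ with values in $[0,1]$, equal to $1$ on $[-\frac1{16},\frac1{16}]$ and supported in $[-\frac1{10},\frac1{10}]$. Let $\chi$ be the product of $\chi_0(y)$ over the gap particles $y$. For $z_l$ in the annulus $\mathcal A=\{\frac18<|z|<\frac12\}$, define the holomorphic functions
$$m_j(z_1,\dots,z_j)=\mathbb E\big[\chi X(z_1)\cdots X(z_j)\big].$$
All estimates below are locally uniform on $\mathcal A^j$. By Lemma 4 and Proposition 3,
$$m_0=1+O(N^{-\infty}),\qquad m_j=O(N^{(1-\delta)j}).$$

**The recursion.** Define
$$\Lambda f=\frac1{2\pi\mathrm i}\oint_{|z|=1/4}\frac{f(z)\,dz}{zR(z)}.$$
If $f$ is holomorphic in the disc $|z|<\frac12$, then $\Lambda f=f(0)$. On the support of $\chi$, the function $X/u$ has exactly $k$ poles inside the contour, each of residue one. So there $\Lambda(LX)=-2k$.

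Apply (2.1) with $h=h_z-h_{\mathrm i/4}$ and $F=\chi\prod_{l=1}^jX(z_l)$. Real $z\in\mathcal A$ are allowed, since no particle is near $z$ on the support of $\chi$. The term containing $\partial_h\chi$ is $O(N^{-\infty})$, by Lemma 4, Proposition 3 and Cauchy–Schwarz.

Now use Lemma 1 and apply $1-\Lambda$ in the variable $z$. This removes all terms independent of $z$. Dividing by $\kappa NL(z)$, and writing $\mathbf z=(z_1,\dots,z_j)$, we get
$$m_{j+1}(z,\mathbf z)=\mu(z)m_j(\mathbf z)+\sum_{l}\mathcal C(z,z_l)m_{j-1}(\mathbf z\setminus z_l)+\frac{\mathcal T_j}N+O(N^{-\infty}).\tag{5.2}$$
Here
$$\mu=\frac{u\,(2k+r-r(0))}{2zR},\qquad\mathcal C(z,\zeta)=-\frac{u(z)u(\zeta)}{2\kappa R(z)}\,\partial_\zeta\frac{R(z)-R(\zeta)}{z-\zeta},$$
$$\mathcal T_j=-\frac1L(1-\Lambda)\,\mathbb E\,\chi\Big\{Q[X](z)\prod_lX(z_l)+\frac1\kappa\sum_l\mathsf S[X](z,z_l)\prod_{l'\ne l}X(z_{l'})\Big\}.$$
The expression $\mathcal T_j$ is linear in $(m_j,m_{j+1},m_{j+2})$. By Cauchy's estimates, its supremum on a compact set is at most a constant times their suprema on larger compact sets. As a linear operator, it is independent of $n$ and continuous in $\tau\in[0,1]$. So are $\mu$ and $\mathcal C$.

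**Boundedness.** Suppose that, for some $i\ge0$,
$$m_j=O\big(1+N^{(1-\delta)j-i\delta}\big)\quad\text{for all }j.\tag{5.3}$$
Then $N^{-1}\mathcal T_j=O(1+N^{(1-\delta)(j+1)-(i+1)\delta})$. Induction on $j$ in (5.2) gives (5.3) with $i+1$ in place of $i$. Since (5.3) holds for $i=0$, every $m_j$ is $O(1)$.

**Expansion.** Suppose that every $m_j$ has an expansion in powers of $1/N$, with error $O(N^{-i})$ and coefficients continuous in $\tau\in[0,1]$. We have just proved this for $i=0$. Then $N^{-1}\mathcal T_j$ has such an expansion with error $O(N^{-i-1})$. By (5.2) and induction on $j$, so does every $m_j$.

Thus the $m_j$ have expansions to all orders. The leading terms of $m_1$ and $m_2$ are $\mu(z)$ and $\mu(z)\mu(\zeta)+\mathcal C(z,\zeta)$.

The case $F=\chi$ of (2.1) gives $\mathbb E\chi U(z)=\mathbb E\chi U(\mathrm i/4)+O(N^{-\infty})$. Wherever the gap particles lie, they contribute $O(1)$ to $H(\mathrm i/4)$ and $H'(\mathrm i/4)$. So removing $\chi$ on the right costs $O(N^{-\infty})$. Applying $\Lambda$ yields
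$$A=N(r(0)-2k)+\Lambda\,\mathbb E\chi Q[X]+O(N^{-\infty}).\tag{5.4}$$
This proves that $A$ has an expansion, with
$$A_0=\Lambda\Big(\frac p{u^2}\big(\mu^2+\mathcal C(z,z)+qu\mu'\big)+\ell\mu\Big).$$

**The first two coefficients.** Write $\sigma=(1-\xi z)^2-dz^2$ and $u=1+u_2z^2$. Then $R=1-\xi z-\frac d2z^2+\cdots$ and $\mathcal C(0,0)=d/(4\kappa)$.

In the bulk, $(\xi,d,u_2)=(0,1-\tau^2,\tau^2)$. In the soft case, $(\xi,d,u_2)=(\frac{1+\tau}2,\frac{(1-\tau)^2}4,0)$. In both cases $r=-q(1-\xi z)/R$, so $r(0)=-q$ and
$$\mu=\frac kz+k\xi+\Big(k\big(\xi^2+\tfrac d2+u_2\big)-\frac{qd}4\Big)z+O(z^2).$$
Taking the residue gives
$$A_0=K\big(\xi^2+\tfrac d2+u_2\big)+\tfrac d4(\kappa^{-1}-q^2).$$
This is (5.1), since $\kappa^{-1}-q^2=-4\gamma/\kappa$.

In the hard case, $\xi=\frac{1+\tau^2}2$ and $r=-a+((a-q)\xi+b\tau^2)z+O(z^2)$. Hence $\mu=k/z+\mu_0+O(z)$, where $\mu_0=k\xi+\frac12((a-q)\xi+b\tau^2)$. Therefore
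$$A_0=(2k+a)\mu_0-\xi k^2+qk\xi-k(a\xi+b\tau^2)=B\xi+\tfrac12ab\tau^2.$$
In all cases $r(0)-2k=-J$. ∎

## 6. The constant of integration

Let $n_*=\sqrt{n(n+a+b-q)}$, and recall that $\eta=\frac{1-\tau}{1+\tau}$. In the bulk, soft and hard cases respectively, define
$$\Phi_n=\frac\kappa2(n^2+K)\log(1-\tau^2)+\frac{\kappa Jn}2\log\frac{1+\tau}{1-\tau}+\Big(\gamma-\frac{\kappa K}2\Big)\log\tau,$$
$$\begin{aligned}\Phi_n={}&\kappa n^2\Big(\log\eta-2\eta+\frac{\eta^2+3}2\Big)+\kappa Jn\Big(\operatorname{artanh}\sqrt{1-\eta^2}-\sqrt{1-\eta^2}\Big)\\&+\kappa K\log\eta+\Big(\frac\gamma2-\frac{3\kappa K}4\Big)\log(1-\eta^2),\end{aligned}$$
$$\Phi_n=\kappa\Big(n_*^2+B+\frac{ab}2\Big)\log(1-\tau^2)+\kappa Jn_*\log\frac{1+\tau}{1-\tau}-\kappa B\log\tau .$$
Differentiation and (5.1) show that, in each case,
$$\Phi_n'(\tau)=-\nu\kappa\,\frac{N^2-JN+A_0}{\tau(1-\tau^2)}.\tag{6.1}$$

**Lemma 6.** *Let $\tau_n=1-n^{-10}$. Then $\log P_n(\tau_n)-\Phi_n(\tau_n)=\Xi_n+o(1)$, where*
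$$\Xi_n=\begin{cases}\log C^{\rm b}+(\gamma-\frac{\kappa K}2)\log n&\text{bulk},\\[2pt] \log C^{\rm s}-(\frac\gamma2-\frac{3\kappa K}4)\log(2^{1/3}n^{-2/3})&\text{soft},\\[2pt] \log C^{\rm h}-\kappa B\log(2n)&\text{hard}.\end{cases}$$

*Proof.* We use Selberg's integral and its limiting cases [F3, Chapter 4]. Let $\Delta$ be the Vandermonde product. The integral $\frac1{j!}\int|\Delta(y)|^{2\kappa}\prod_{i=1}^j f(y_i)\,dy$ has the following values.

For $f=y^{x}(1-y)^{x'}$ on $(0,1)$ it is
$$\mathcal S_j(x,x')=\prod_{i=0}^{j-1}\frac{\Gamma(1+x+i\kappa)\,\Gamma(1+x'+i\kappa)\,\Gamma((i+1)\kappa)}{\Gamma(2+x+x'+(j+i-1)\kappa)\,\Gamma(\kappa)}.$$
For $f=y^xe^{-y}$ on $(0,\infty)$ it is
$$\mathcal L_j(x)=\prod_{i=0}^{j-1}\frac{\Gamma(1+x+i\kappa)\,\Gamma((i+1)\kappa)}{\Gamma(\kappa)}.$$
For $f=e^{-y^2/2}$ on $\mathbb R$ it is $e^{jc_\kappa}\Pi_j$, where $c_\kappa=\log(2\pi/\Gamma(\kappa))$. The circular analogue with $n$ points is
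$$Z_n=\frac{(2\pi)^n\,\Gamma(1+n\kappa)}{n!\,\Gamma(1+\kappa)^n}.$$

**Reduction to products.** Put $m=n-k$. At $\tau=\tau_n$, the outer region has length $O(n^{-5})$ in the original variable. It collapses to the point $\phi=\pi$, $\lambda=0$ or $\lambda=1$.

In the interaction between gap and outer particles, replace each outer particle by that point. If all gap particles are at distance at least $\frac12$ from the point, this changes the integrand by a factor $1+O(n^{-4})$. The remaining region contributes an exponentially small fraction, both before and after the replacement. Indeed, a gap particle there has interaction at most $(2/3)^{2\kappa m}$ with the outer particles.

Within the outer region we may also replace chords by arcs, and the smooth factors of the weight by constants. This costs a factor $1+o(1)$. Hence $P_n(\tau_n)$ is asymptotic, in the three cases, to
$$\big(4\sqrt{1-\tau^2}\big)^{\kappa m(m-q)}\frac{\mathcal S_m(0,0)\,\mathcal I}{Z_n},\qquad(4\kappa n\eta)^{\kappa m(m-q)}\frac{\mathcal S_m(0,0)\,\mathcal L_k(2\kappa m)}{\mathcal L_n(0)},$$
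$$(1-\tau^2)^{\kappa m(m+b-q)}\frac{\mathcal S_m(0,\kappa b)\,\mathcal S_k(\kappa a,\kappa b+2\kappa m)}{\mathcal S_n(\kappa a,\kappa b)},$$
where
$$\mathcal I=\frac1{k!}\int_{(-\pi,\pi)^k}|\Delta(e^{\mathrm i\phi})|^{2\kappa}\prod_j\big(2\cos\tfrac{\phi_j}2\big)^{2\kappa m}d\phi .$$
Up to $o(1)$, the corresponding values of $\Phi_n(\tau_n)$ are
$$\kappa m(m-q)\log\sqrt{1-\tau^2}+\kappa Jn\log2,$$
$$\kappa m(m-q)\log\eta+\tfrac32\kappa n^2+\kappa Jn(\log2-1),$$
$$\kappa m(m+b-q)\log(1-\tau^2)+\kappa J(2n+a+b-q)\log2 .$$
The last formula uses $n_*=n+\frac12(a+b-q)+O(1/n)$. So the dependence on $\tau$ cancels in $\log P_n-\Phi_n$.

**Asymptotics of the products.** We use three standard properties of the double gamma function [R]. With $\theta=(\kappa+\kappa^{-1})/24$, they are
$$\prod_{i=0}^{j-1}\Gamma(x+i\kappa)=(2\pi)^{j/2}e^{D(x)-D(x+j\kappa)},\qquad D(\kappa)=D(1)+\tfrac12\log\kappa,$$
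$$\psi(x):=-D\big(\kappa x+\tfrac{1+\kappa}2\big)=\tfrac{\kappa x^2}2\big(\log\kappa x-\tfrac32\big)-\theta\log\kappa x+o(1)\qquad(x\to\infty).$$
The first gives
$$\log\mathcal L_n(0)=nc_\kappa+D(1)+D(\kappa)+\psi(n-\tfrac q2)+\psi(n+\tfrac q2),$$
$$\begin{aligned}\log\mathcal S_j(\kappa a,\kappa b)={}&jc_\kappa+D(1+\kappa a)+D(1+\kappa b)+D(\kappa)\\&+\psi(j+a-\tfrac q2)+\psi(j+b-\tfrac q2)+\psi(j+\tfrac q2)\\&+\psi(j+a+b-\tfrac{3q}2)-\psi(2j+a+b-\tfrac{3q}2).\end{aligned}$$

Put $l=\log(\kappa n)$, and note that $\theta=\frac\gamma6+\frac18$ and $\kappa q^2=4\gamma+1$. Expand $\psi$, use Stirling's formula for $Z_n$, and use Laplace's method for the $k$-fold integrals. Up to $o(1)$, we obtain
$$\begin{aligned}\log\mathcal S_m(0,0)={}&mc_\kappa+2D(1)+D(\kappa)+\kappa qn(l-1)+(\gamma-\kappa kq)l\\&+\big[\theta-\tfrac\kappa2(2m-\tfrac{3q}2)^2\big]\log2,\\
\log Z_n={}&nc_\kappa+\kappa qn(l-1)+\tfrac12\log\kappa,\\
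\log\mathcal L_n(0)={}&nc_\kappa+D(1)+D(\kappa)+\kappa n^2(l-\tfrac32)+\tfrac{2\gamma}3l,\\
\log\mathcal I={}&kc_\kappa+\log\Pi_k+2\kappa km\log2-\tfrac\kappa2k(k-q)(l-\log2),\\
\log\mathcal L_k(2\kappa m)={}&kc_\kappa+\log\Pi_k+2\kappa kn(l+\log2-1)-\tfrac\kappa2k(3k+q)(l+\log2).\end{aligned}$$
In the hard case, again up to $o(1)$,
$$\begin{aligned}\log\frac{\mathcal S_m(0,\kappa b)}{\mathcal S_n(\kappa a,\kappa b)}={}&-kc_\kappa+D(1)-D(1+\kappa a)-\tfrac\kappa2\big(a(a-q)+2qk\big)l\\&+\tfrac{\kappa J}2(4n+a-2k+2b-3q)\log2,\\
\log\mathcal S_k(\kappa a,\kappa b+2\kappa m)={}&kc_\kappa+\log\Pi_k+D(1+\kappa a)-D(1+\kappa(a+k))\\&-\kappa k(k+a-q)(l+\log2).\end{aligned}$$

On substitution, every term with a factor $n$ or $n^2$ cancels. What remains of $\log P_n-\Phi_n$ in the three cases is
$$3D(1)+\log\Pi_k+\big(\gamma-\tfrac{\kappa K}2\big)l-\big(1+\tfrac{13\gamma}3+\tfrac{3\kappa K}2\big)\log2,$$
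$$D(1)+\log\Pi_k+\big(\tfrac\gamma3-\tfrac{\kappa K}2\big)l-\big(1+\tfrac{13\gamma}3+\tfrac{3\kappa K}2\big)\log2,$$
$$D(1)-D(1+\kappa(a+k))+\log\Pi_k-\kappa B(l+\log2)-\kappa\big(2k(k+a)+qa\big)\log2 .$$
These are the three values of $\Xi_n$. ∎

## 7. Proof of the main theorem

Combine (2.3), Proposition 5, (6.1) and Lemma 6. Note that $N(\tau)$ is increasing in $\tau$. So for any order $j\ge1$, if $\tau\le\tau_n$ and $N(\tau)$ exceeds a threshold depending on $j$, then
$$\begin{aligned}\log P_n(\tau)={}&\Phi_n(\tau)+\Xi_n+o(1)\\&+\nu\kappa\int_\tau^{\tau_n}\Big(\sum_{i=1}^{j-1}\frac{A_i(t)}{N(t)^i}+O\big(N(t)^{-j}\big)\Big)\frac{dt}{t(1-t^2)}.\end{aligned}\tag{7.1}$$
The $o(1)$ is as $n\to\infty$ and does not depend on $\tau$.

We have $N(t)\asymp nt^\rho$, where $\rho=\frac32$ in the soft case and $\rho=1$ otherwise. The range $t\ge\frac12$ therefore contributes $O(n^{-1}\log n)$ to the integral. Taking $j=1$ gives the finite-$n$ result.

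**Theorem 2.** *For each of the three ensembles there is $N_0$ such that, as $n\to\infty$,*
$$\log P_n(\tau)=\Phi_n(\tau)+\Xi_n+O(1/N)+o(1),$$
*uniformly over all $\tau\le1-n^{-10}$ with $N\ge N_0$.*

*Proof of Theorem 1.* We use three known limit theorems.

* For the circular ensemble, the points $n\phi_i/2\pi$ converge in law to $\mathrm{Sine}_\beta$ with density one [KS, N].
* For the Laguerre ensemble, any fixed number of the largest points $(\lambda_i-4n)/(2^{4/3}n^{1/3})$ converge jointly in law to those of $\mathrm{Airy}_\beta$ [RRV].
* For the Jacobi ensemble with $b>q$, any fixed number of the smallest points $4n^2\lambda_i$ converge jointly in law to those of the hard-edge process [HM]. We take $b=1$.

Accordingly, in the three cases choose
$$\tau=\sin\frac{\pi s}{2n},\qquad\eta=1-s(2n)^{-2/3},\qquad\tau=\frac{\sqrt s}{2n}.$$
Then $P_n(\tau)\to E(k;s)$ for all but countably many $s$. Also $N\to N_\infty$, where $N_\infty$ equals $\pi s/2$, $(s/2)^{3/2}$ and $\sqrt s/2$ respectively.

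In $\Phi_n+\Xi_n$ the multiples of $\log n$ cancel. In the soft case this uses $1-\eta^2\sim2^{1/3}sn^{-2/3}$. Taylor expansion then shows that $\Phi_n+\Xi_n$ converges to the first four terms of the corresponding formula in Theorem 1.

In the part $t\le\frac12$ of the integral (7.1), substitute $t=\tau y$. We have $N(\tau y)\to N_\infty y^\rho$ and $N(\tau y)\ge cN(\tau)y^\rho$. By dominated convergence and continuity of the $A_i$, the last term of (7.1) equals
$$\sum_{i=1}^{j-1}\frac{\nu\kappa A_i(0)}{\rho\,i}\,N_\infty^{-i}+O(N_\infty^{-j})+o(1).\tag{7.2}$$
The implied constant is independent of $s$ and $n$.

Letting $n\to\infty$ proves the expansions for all large $s$ outside a countable set. Our intervals are open and increase with $s$, so $E(k;s)$ is left-continuous in $s$. The expansions therefore hold for all large $s$. ∎
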